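\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thrm}{Main Theorem}
\newtheorem*{thrmB}{Theorem~\ref{stretch}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\V{{\mathbb V}}
\def\cL{{\mathcal L}}
\def\cK{{\mathcal K}}
\def\cO{{\mathcal O}}
\def\cS{{\mathcal S}}
\def\cT{{\mathcal T}}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\title{The Tits alternative for cluster modular groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cluster algebras of finite mutation type were classified by Felikson, Shapiro and Tumarkin, and most of their modular groups are close to mapping class groups of surfaces. No such description is available for other cluster algebras. We prove that the modular group of every skew-symmetrizable cluster algebra satisfies the Tits alternative: each subgroup is virtually solvable or contains a free group of rank two. We also show that the rate of degree growth of every element is an algebraic unit, and that subexponential degree growth is always polynomial. The proofs use a space of laminations with an intersection form, which exists for an arbitrary exchange matrix.
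\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A cluster algebra of Fomin and Zelevinsky~\cite{FZ1} is built from one seed by repeated mutations. A sequence of mutations that brings the exchange matrix back to its initial value defines a symmetry of the algebra. These symmetries form the \emph{cluster modular group}~\cite{FG,ASS}, which is a group of birational transformations of $n$-dimensional space. Precise definitions are given in Section~\ref{cluster}.

In~\cite{FST}, Felikson, Shapiro and Tumarkin classified the skew-symmetric cluster algebras of finite mutation type. In rank at least $3$, these are the algebras of triangulated surfaces and eleven exceptional ones. For surfaces the modular group is closely related to the mapping class group, whose subgroups satisfy the Tits alternative by theorems of Ivanov~\cite{Iv} and McCarthy~\cite{Mc}. For the five exceptional algebras that are neither finite nor affine, free subgroups were announced in~\cite[Section~8]{FST}, by analogy with the theorem of Tits~\cite{Ti}. They were constructed case by case in~\cite{FSTT}.

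Almost all cluster algebras lie outside this classification, and their modular groups form a rich family. The Weyl group of any symmetrizable Kac--Moody algebra embeds in one of them~\cite{IIO}. Braid groups and mapping class groups act by cluster transformations on Grassmannians and higher Teichm\"uller spaces~\cite{Fr,GS}. The general theory has so far needed additional hypotheses. Ishibashi developed a Nielsen--Thurston classification~\cite{I1} and proved a fixed point theorem~\cite{I2} under suitable conditions on the mutation class. Ishibashi and Kano~\cite{IK} studied the entropy of mutation loops that are sign-stable. On the birational side, the Tits alternative holds for the Cremona group of the plane~\cite{Can,U}, but we know of no counterpart in higher dimension.

\emph{The goal} of this paper is to prove the Tits alternative with no assumption on the exchange matrix.

\begin{thrm}[Theorem~\ref{tits}]
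Let $\Gamma$ be the modular group of a skew-symmetrizable cluster algebra. Every subgroup of $\Gamma$ either contains a free group of rank two, or is virtually solvable of finite Hirsch length.
\end{thrm}

In particular, $\Gamma$ has no infinite torsion subgroups and no subgroups of intermediate growth, and it does not contain Thompson's group $F$ (Corollary~\ref{conseq}).

\begin{remark}
The subgroup need not be finitely generated. Frozen variables give nothing new, since the cluster automorphisms that fix them form a subgroup of the modular group of the mutable part. For mapping class groups, ``solvable'' can be replaced by ``abelian''~\cite{BLM}. We do not know whether this is true in general.
\end{remark}

The same method describes the growth of a single element. Write $\deg u$ for the degree of the Laurent expansion of a cluster variable $u$ with principal coefficients, that is, the largest $\ell^1$-norm of its exponent vectors. The \emph{stretch factor} of $\gamma\in\Gamma$ is
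$$\lambda(\gamma)=\sup_u\ \limsup_{r\to\infty}\,(\deg\gamma^ru)^{1/r}.$$

\begin{thrmB}
In rank $n$, the number $\lambda(\gamma)$ is an algebraic unit of degree at most $n$, and $\lambda(\gamma)=\lambda(\gamma^{-1})$. If $\lambda(\gamma)=1$, then $\deg\gamma^ru=O(r^{4n+1})$ for every cluster variable $u$.
\end{thrmB}

This is the analogue of Thurston's theorem on pseudo-Anosov dilatations~\cite{Th}, and it requires no sign stability. For general birational maps the rate of degree growth can be transcendental~\cite{BDJK}.

\medskip

Section~\ref{cluster} collects the definitions and the results that we quote, and Section~\ref{ideas} outlines the argument. The space of laminations is constructed in Section~\ref{lam}. Sections~\ref{slow} and~\ref{fast} treat subgroups with subexponential and with exponential degree growth. The Main Theorem is deduced in Section~\ref{alt}, and Section~\ref{growth} deals with stretch factors.

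\section{Cluster algebras, mutations, and modular groups}
\label{cluster}

We write $[a]_+=\max(a,0)$. An integer $n\times n$ matrix $B=(b_{ij})$ is \emph{skew-symmetrizable} if $d_ib_{ij}=-d_jb_{ji}$ for some positive integers $d_i$. We always take the smallest such integers and put $D=\mathrm{diag}(d_1,\dots,d_n)$.

A \emph{seed} is a pair $(x,B)$, where $x=(x_1,\dots,x_n)$ freely generates a field of rational functions over $\Q$. Its \emph{mutation} in direction $k$ replaces $x_k$ by
$$x_k'=x_k^{-1}\Bigl(\prod_i x_i^{[b_{ik}]_+}+\prod_i x_i^{[-b_{ik}]_+}\Bigr).$$
It also changes the signs in row and column $k$ of $B$, and adds $\frac12(|b_{ik}|b_{kj}+b_{ik}|b_{kj}|)$ to every other entry $b_{ij}$. The matrix $D$ is unchanged.

Fix an initial seed $t_0=(x,B)$. From now on, a seed means one obtained from $t_0$ by mutations and renumberings of the indices. The functions occurring in these seeds are the \emph{cluster variables}.

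\begin{definition}
The \emph{cluster modular group} $\Gamma$ consists of the automorphisms $\gamma$ of $\Q(x_1,\dots,x_n)$ for which $((\gamma x_1,\dots,\gamma x_n),B)$ is a seed.
\end{definition}

The group $\Gamma$ permutes the seeds and the cluster variables.

With principal coefficients $Y_1,\dots,Y_n$ at a seed $t=(x,B)$, a cluster variable $u$ has the expansion $x^{g}F(\hat Y)$, where $\hat Y_j=Y_j\prod_ix_i^{b_{ij}}$~\cite{FZ4}. Here $g=g^t(u)\in\Z^n$ is the \emph{$g$-vector} and $F=F_u^t$ is the \emph{$F$-polynomial}. Let $f=f^t(u)$ be the vector whose entry $f_i$ is the degree of $F$ in its $i$-th variable. For the $i$-th variable of $t$ itself, $g=e_i$ and $F=1$.

We use three standard facts. They were proved or conjectured in~\cite{FZ4}, and they hold for all skew-symmetrizable matrices by~\cite{GHKK,NZ,CL}.

\begin{itemize}
\item[(F1)] The data $g^t(u)$ and $F_u^t$ depend only on $u$ and $t$, and $u$ is determined by $g^t(u)$. The polynomial $F_u^t$ has positive coefficients and constant term $1$.
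\item[(F2)] Let $g',F'$ be the data of $u$ in the seed obtained from $t$ by mutation in direction $k$. Then
\begin{equation}\label{gmut}
g'_k=-g_k,\qquad g'_j=g_j+[-b_{jk}]_+g_k+b_{jk}[g_k]_+\quad(j\ne k),
\end{equation}
\begin{equation}\label{Fmut}
F(Y)=(1+Y_k)^{[-g_k]_+}(1+Y_k^{-1})^{-[g_k]_+}F'(Y'),
\end{equation}
where $Y'_k=Y_k^{-1}$ and $Y'_j=Y_jY_k^{[b_{kj}]_+}(1+Y_k)^{-b_{kj}}$ for $j\neq k$.
\item[(F3)] Replacing $B$ by $-B$ does not change the cluster variables. If $\bar g,\bar F$ are the data of $u$ for $-B$, then $\bar F(Y)=Y^fF(Y_1^{-1},\dots,Y_n^{-1})$. In particular, $f$ is the same for $B$ and $-B$.
\end{itemize}

We also quote the following results on groups.

\begin{itemize}
\item[(G1)] A subgroup of $\GL_m(\Z)$ without free subgroups of rank two is virtually solvable~\cite{Ti}. It is then virtually polycyclic by Mal'cev's theorem, of Hirsch length at most $m^2$ (see~\cite{Se}).
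\item[(G2)] A finitely generated group whose balls of radius $r$ have $O(r^c)$ elements is virtually nilpotent~\cite{Gr}. Its Hirsch length is at most $c$, by the Bass--Guivarc'h formula.
\item[(G3)] The class of elementary amenable groups contains all virtually solvable groups, and is closed under extensions, finite index overgroups and directed unions. On this class the Hirsch length is additive in extensions and equals its supremum over finitely generated subgroups~\cite{Hi}. If it is finite, then the group has a locally finite normal subgroup with virtually solvable quotient~\cite{HL}.
\item[(G4)] The finite groups of automorphisms of $\Q(x_1,\dots,x_n)$ have order bounded in terms of $n$ (\cite[Theorem~1.4]{PS}, together with~\cite{Bi}).
\end{itemize}

\section{Ideas of the proof}
\label{ideas}

To a cluster variable we attach the vector $(f,g)\in\Z^{2n}$. The closure $\cL$ of the rays through these vectors plays the role of the space of measured laminations. The group $\Gamma$ acts on $\cL$ by piecewise linear maps and preserves a continuous, nonnegative, symmetric function $E(y,z)$. On cluster variables, $E$ is the $E$-invariant of Derksen, Weyman and Zelevinsky~\cite{DWZ}. Its skew-symmetrizable versions are the compatibility degree of Fu and Gyoda~\cite{FuG} and the $F$-invariant of Cao~\cite{Cao}. We use Cao's tropical formula for it.

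Everything rests on the inequality
$$E(y,z)\ge-\ell(y)\ell(z),$$
which holds for each function $\ell$ whose sign selects the linear branch of a mutation. Thus laminations with small intersection are moved by almost the same matrix. On a set where $E$ vanishes, the whole group acts linearly. Linearity on sign-coherent sets is the principle behind Reading's mutation fan~\cite{Re}. Eventual sign coherence along mutation sequences is studied in~\cite{GN,BN}.

Let $H\subset\Gamma$ be finitely generated. If degrees in $H$ grow subexponentially, the inequality makes the action on a ball in $H$ linear up to a small error. A linear action cannot have intermediate degree growth, and we deduce that $H$ is virtually nilpotent (Theorem~\ref{gap}).

If degrees grow exponentially, we consider limits of rescaled elements of $H$, as is done for linear groups in~\cite{AMS,Wi}. The form $E$ vanishes on the image of such a limit, so the limit has finite rank. Limits of minimal rank give a graph on $H$. A clique of size four in this graph yields a free subgroup. If there is no such clique, the graph has finite chromatic number, and a subgroup of finite index acts linearly and nontrivially on a set of laminations (Theorem~\ref{key}). We then apply the theorem of Tits to this action and pass to its kernel. This can be repeated at most $2n$ times.

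\section{Laminations and the intersection form}
\label{lam}

For $\xi\in\R^n$ let $F[\xi]$ be the maximum of $\xi\cdot m$ over the exponent vectors $m$ of $F$. By (F1), $F[\xi]\ge0$. Consider a mutation in direction $k$ and put
$$\xi'_k=-\xi_k,\qquad \xi'_j=\xi_j+[b_{kj}]_+\xi_k-b_{kj}[\xi_k]_+\quad(j\ne k).$$
Substituting $Y_i=\tau^{\xi_i}$ in~\eqref{Fmut} and letting $\tau\to+\infty$ gives
\begin{equation}\label{trop}
F[\xi]-F'[\xi']=[-g_k]_+[\xi_k]_+-[g_k]_+[-\xi_k]_+ .
\end{equation}

The next lemma is a form of the initial-seed mutation rule of Fujiwara and Gyoda~\cite{FjG}.

\begin{lemma}\label{fmut}
We have $\bar g=g+Bf$ and $f'_j=f_j$ for $j\ne k$. Moreover,
\begin{equation}\label{feq}
\begin{aligned}
f_k+f'_k&=\sum_j[b_{kj}]_+f_j+[g_k]_++[-\bar g_k]_+\\
&=\sum_j[-b_{kj}]_+f_j+[-g_k]_++[\bar g_k]_+ .
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
For the matrix $-B$, the rule $\xi\mapsto\xi'$ sends $-\xi$ to $-\xi'$. By (F3), $\bar F[-\xi]=F[\xi]-f\cdot\xi$, and similarly in the new seed. Subtract~\eqref{trop} for $-B$ and $-\xi$ from~\eqref{trop} for $B$ and $\xi$. We get
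$$f\cdot\xi-f'\cdot\xi'=([-g_k]_++[\bar g_k]_+)[\xi_k]_+-([g_k]_++[-\bar g_k]_+)[-\xi_k]_+ .$$
The choice $\xi=e_j$ gives $f_j'=f_j$. The choices $\xi=-e_k$ and $\xi=e_k$ give the two lines of~\eqref{feq}. Their difference shows that $\bar g_k=g_k+(Bf)_k$, and $k$ is arbitrary.
\end{proof}

Put $w^t(u)=(f^t(u),g^t(u))\in\Z^{2n}$, and identify $u$ with $w^{t_0}(u)$.

\begin{definition}
The \emph{space of laminations} $\cL\subset\R^{2n}$ is the closure of the set of all nonnegative multiples of cluster variables. We write $|y|$ for the $\ell^1$-norm on $\R^{2n}$.
\end{definition}

By~\eqref{gmut} and the first line of~\eqref{feq}, a mutation of the seed changes $w^t$ by a continuous, positively homogeneous map. This map is linear once the signs of $g_k$ and $\bar g_k=g_k+(Bf)_k$ are fixed. Each of its four branches is a block triangular integer matrix with two diagonal blocks in $\GL_n(\Z)$.

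Hence $f^t$, $g^t$ and $\bar g^t$ extend continuously to $\cL$ for every seed $t$. We call the functions $g^t_k$ and $\bar g^t_k$ on $\cL$ \emph{switches}. Since $w^{t_0}(\gamma u)=w^{\gamma^{-1}t_0}(u)$, the group $\Gamma$ acts on $\cL$. Each element acts as a composition of such changes of seed and a renumbering.

\begin{prop}\label{form}
There is a continuous symmetric function $E\colon\cL\times\cL\to\R_{\ge0}$, positively homogeneous in each argument, with the following properties.
\begin{enumerate}
\item If $v$ is the $i$-th variable of a seed $t$, then $E(y,v)=d_if_i^t(y)$.
\item $E(\gamma y,\gamma z)=E(y,z)$ for $\gamma\in\Gamma$, and $E(y,y)=0$.
\item $E(y,z)\ge-\ell(y)\ell(z)$ for every switch $\ell$.
\end{enumerate}
\end{prop}

\begin{proof}
For cluster variables $u,v$ put
$$e^t(u,v)=F_u^t[Dg^t(v)]\ge0,\qquad E(u,v)=e^t(u,v)+e^t(v,u).$$
If $\xi=Dg^t(v)$, then $\xi'=Dg^{t'}(v)$ by~\eqref{gmut}, where $t'$ is the mutated seed. So~\eqref{trop} gives
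\begin{equation}\label{echange}
e^t(u,v)-e^{t'}(u,v)=d_k\bigl([-g_k(u)]_+[g_k(v)]_+-[g_k(u)]_+[-g_k(v)]_+\bigr).
\end{equation}
The right side is antisymmetric in $u$ and $v$. Thus $E(u,v)$ is independent of $t$, and hence $\Gamma$-invariant. Computing it in a seed containing $v$ gives (1) and $E(v,v)=0$.

If $g_k(u)<0<g_k(v)$, then~\eqref{echange} yields $E(u,v)\ge e^t(u,v)\ge|g_k(u)g_k(v)|$. By symmetry, (3) holds for $\ell=g_k^t$. By (1) and (F3), the matrix $-B$ defines the same function $E$. So (3) also holds for $\ell=\bar g_k^t$.

It remains to extend $E$ continuously, after which (1)--(3) pass to the limit. Let $P_u$ be the Newton polytope of $F_u^{t_0}$. Let $\widetilde\cL$ be the closure of the set of pairs $(cu,cP_u)$, $c\ge0$, in the product of $\R^{2n}$ and the space of compact convex sets with the Hausdorff metric. Since $P_u\subset\prod_i[0,f_i(u)]$, the projection $\widetilde\cL\to\cL$ is proper and surjective, by Blaschke's selection theorem. The function
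$$\widetilde E\bigl((y,P),(z,P')\bigr)=\max_{m\in P}m\cdot Dg(z)+\max_{m\in P'}m\cdot Dg(y)$$
is continuous on $\widetilde\cL\times\widetilde\cL$. When $(z,P')=(cv,cP_v)$, it equals $cd_if_i^t(y)$ by (1) and continuity, so it does not depend on $P$. Such pairs are dense, so $\widetilde E$ never depends on $P$. By symmetry it does not depend on $P'$ either. By properness it descends to a continuous function on $\cL\times\cL$.
\end{proof}

We write $a\lesssim b$ if $a\le Cb$ for a constant $C$, and $a\asymp b$ if also $b\lesssim a$. Let $\Delta=\{x_1,\dots,x_n,x_1',\dots,x_n'\}$ consist of the initial variables and their neighbors. For $\gamma\in\Gamma$ put
$$\|\gamma\|=\max\{|\gamma y|:\ y\in\cL,\ |y|=1\}.$$
Clearly $\|\gamma\gamma'\|\le\|\gamma\|\,\|\gamma'\|$.

\begin{lemma}\label{norms}
With constants depending only on $B$, we have
\begin{gather*}
E(y,z)\lesssim|y||z|,\qquad |y|\asymp\sum_{v\in\Delta}E(y,v),\\
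\|\gamma\|\asymp\max_{v\in\Delta}|\gamma v|\asymp\|\gamma^{-1}\|.
\end{gather*}
\end{lemma}

\begin{proof}
The first estimate follows from continuity and homogeneity. Next, $\sum_{v\in\Delta}E(y,v)=\sum_kd_k(f_k+f_k')$, where $f_k'$ is taken after mutation in direction $k$. Since $f_k,f_k'\ge0$ and $|g_k|\le f_k+f_k'$ by~\eqref{feq}, the second estimate follows.

Put $m(\gamma)=\sum_{u,v\in\Delta}E(\gamma u,v)$. Then $m(\gamma)=m(\gamma^{-1})$ and $m(\gamma)\asymp\max_{\Delta}|\gamma v|\lesssim\|\gamma\|$. Conversely, $|\gamma y|\asymp\sum_{v\in\Delta}E(y,\gamma^{-1}v)\lesssim m(\gamma^{-1})|y|$.
\end{proof}

A subset $C\subset\cL$ is \emph{isotropic} if $E$ vanishes on $C\times C$.

\begin{lemma}\label{linear}
Let $C\subset\cL$ be isotropic.
\begin{enumerate}
\item Each $\gamma\in\Gamma$ agrees on $C$ with a block triangular matrix $A_\gamma$ having two diagonal blocks in $\GL_n(\Z)$.
\item For each $z\in\cL$, the function $E(\cdot,z)$ on $C$ extends linearly to the span of $C$.
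\item If $H\subset\Gamma$ preserves $C$, there is a homomorphism $H\to\GL_m(\Z)$, $m\le2n$, whose kernel is the pointwise stabilizer of $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Proposition~\ref{form}(3), no switch takes both signs on $C$. So one branch of each mutation serves for all points of $C$. This proves (1), and also (2) when $z$ is a multiple of a cluster variable. Every linear relation among points of $C$ is then respected by $E(\cdot,z)$ for a dense set of $z$, and hence for all $z$.

For (3), let $M$ be the smallest subspace defined over $\Q$ that contains $C$. Since $A_\gamma^{-1}M$ is defined over $\Q$ and contains $C$, we have $A_\gamma M=M$. Two integer matrices that agree on $C$ agree on $M$. Thus $\gamma\mapsto A_\gamma$ defines the required action on the lattice $M\cap\Z^{2n}$.
\end{proof}

\section{Subgroups with subexponential degree growth}
\label{slow}

In this section and the next, $H\subset\Gamma$ is generated by a finite set $S=S^{-1}$ containing the identity. Put
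$$N(r)=\max_{\gamma\in S^r}\|\gamma\|,\qquad \lambda_S=\lim_{r\to\infty}N(r)^{1/r}.$$
The function $N$ is nondecreasing and submultiplicative. So the limit exists, and $N(r)\ge\lambda_S^r$ for all $r$. Constants may now depend on $S$.

\begin{theorem}\label{gap}
If $\lambda_S=1$, then $N(r)\lesssim r^{4n+1}$ for $r\geq1$. In this case $H$ is virtually nilpotent, of Hirsch length at most $n^2(4n+1)$.
\end{theorem}

We need a fact from linear algebra. Write $|y|_V$ for the distance from $y$ to a subspace $V$.

\begin{lemma}\label{matrices}
For a finite family of $d\times d$ real matrices, there are an invariant subspace $V$ and an integer $m\geq1$ with the following properties.
\begin{enumerate}
\item Products of length $r$ have norm $O(r^{d-1})$ on $V$.
\item For each $y\in\R^d$, some product $A$ of length at most $m$ satisfies $|Ay|_V\ge3|y|_V$.
\end{enumerate}
\end{lemma}

\begin{proof}
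Put $V_0=0$. Let $V_{i+1}/V_i$ consist of the vectors of $\R^d/V_i$ whose orbit under all products is bounded. This chain of invariant subspaces stabilizes at some $V$. On $V$, the products are block triangular with at most $d$ uniformly bounded diagonal blocks, which gives (1). Every nonzero vector of $\R^d/V$ has unbounded orbit, so (2) follows from compactness of the unit sphere.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{gap}]
Put $d=2n$ and $\cO_R=S^R\Delta\subset\cL$. Write each $s\in S$ as a composition of mutations and a renumbering. Only finitely many switches occur in these expressions.

\smallskip\noindent\textbf{Step 1: the action on $\cO_R$ is almost linear.}
For $\gamma,\gamma'\in S^R$ and $u,v\in\Delta$ we have $E(\gamma u,\gamma'v)=E(u,\gamma^{-1}\gamma'v)\le C_1N(2R)$, with $C_1\ge1$. Put $\theta=(C_1N(2R))^{1/2}$. By Proposition~\ref{form}(3), a switch cannot take on $\cO_R$ both a value above $\theta$ and a value below $-\theta$. So for each switch $\ell$, one of the functions $\ell$ and $0$ differs from $[\ell]_+$ by at most $\theta$ on all of $\cO_R$. Choosing the corresponding branches, we obtain matrices $A_s$ such that
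\begin{equation}\label{almost}
|sy-A_sy|\lesssim\theta\qquad(y\in\cO_R,\ s\in S).
\end{equation}
The family $(A_s)_{s\in S}$ depends on $R$, but it belongs to a finite list. Let $V$ be the subspace attached to it by Lemma~\ref{matrices}. The integer $m$ and all constants below can be chosen uniformly over the list.

\smallskip\noindent\textbf{Step 2: a slightly smaller ball lies near $V$.}
Let $R=r+mj$ with $r,j\geq1$. By~\eqref{almost} and Lemma~\ref{matrices}(2), there is a constant $C_2\geq 1$ such that every $y\in\cO_{R-m}$ admits $\gamma\in S^m$ with
$$|\gamma y|_V\ge3|y|_V-C_2\theta.$$
If $y\in\cO_r$ and $|y|_V\ge C_2\theta$, we can therefore double the distance to $V$ a total of $j$ times. This gives $2^j|y|_V\lesssim N(mj)N(r)$. Since $\lambda_S=1$, we have $N(mj)\lesssim2^{j/2}$. Hence every $y\in\cO_r$ satisfies
$$|y|_V\lesssim\eta,\qquad\text{where }\eta=\theta+2^{-j/2}N(r).$$

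\smallskip\noindent\textbf{Step 3: a doubling inequality.}
Let $y_0\in\Delta$ and $y_i=s_iy_{i-1}$ with $s_i\in S$, for $1\le i\le r$. Choose $p_i\in V$ with $|y_i-p_i|\lesssim\eta$. By~\eqref{almost}, the vectors $p_i-A_{s_i}p_{i-1}\in V$ have norm $\lesssim\eta$, and so does $p_0$. Lemma~\ref{matrices}(1) gives $|y_r|\lesssim r^d\eta$. By Lemma~\ref{norms},
$$N(r)\le C_3r^d\bigl(\theta+2^{-j/2}N(r)\bigr),$$
with $C_3\geq1$ independent of $r$ and $j$. Take $j=\lceil2\log_2(2C_3r^d)\rceil$. Then $N(r)\le2C_3r^d\theta$. As $j=O(1+\log r)$ and $\lambda_S=1$, we have $\theta^2\lesssim N(2r)N(2mj)\lesssim rN(2r)$. Thus
$$N(r)^2\le C_4r^{2d+1}N(2r)\qquad(r\geq 1).$$

The function $M(r)=N(r)/\bigl(C_4(2r)^{2d+1}\bigr)$ then satisfies $M(2r)\ge M(r)^2$. If $M(r)>1$ for some $r$, iterating this inequality gives $\lambda_S>1$. So $M\le1$, which is the asserted bound.

Finally, by (F1), an element $\gamma$ is determined by the $g$-vectors of $\gamma x_1,\dots,\gamma x_n$. Therefore $|S^r|\lesssim N(r)^{n^2}$, and (G2) applies.
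\end{proof}

\section{Subgroups with exponential degree growth}
\label{fast}

\begin{theorem}\label{key}
Suppose that $\lambda_S>1$ and that $H$ contains no free group of rank two. Then there are a subgroup $H_1\subset H$ of finite index and an $H_1$-invariant isotropic set $C\subset\cL$ such that
\begin{enumerate}
\item $H_1$ acts nontrivially on $C$;
\item $E(y,z)=0$ whenever $y\in C$ and $z\in\cL$ is fixed by $H$.
\end{enumerate}
\end{theorem}

\subsection{Limit operators}
Let $\cK$ be the set of functions $\hat y=E(y,\cdot)$ on $\cL$, where $y\in\cL$, and let $\V$ be its linear span. We give $\V$ the norm $\|\phi\|=\max_{|z|=1}|\phi(z)|$. The map $y\mapsto\hat y$ is continuous, and $\|\hat y\|\asymp|y|$ by Lemma~\ref{norms}. So closed balls in $\cK$ are compact.

The formula $E(\phi,\hat z)=\phi(z)$ extends $E$ to a nondegenerate symmetric bilinear form on $\V$. It is continuous in each variable, and jointly continuous on $\cK\times\cK$. The group $\Gamma$ acts linearly on $\V$ by $(\gamma\phi)(z)=\phi(\gamma^{-1}z)$, preserving $\cK$ and $E$. By Lemma~\ref{norms}, the operator norm of $\gamma$ and the number $\max_{v\in\Delta}\|\gamma\hat v\|$ are both comparable to $\|\gamma\|$. Lemma~\ref{linear}(2) shows that
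\begin{equation}\label{dim}
\text{an isotropic subset of $\cK$ spans a space of dimension at most $2n$.}
\end{equation}

\begin{definition}
A \emph{limit operator} is a pointwise limit $T\colon\V\to\V$ of a sequence $c_j\gamma_j$, where $\gamma_j\in H$, $c_j>0$ and $c_j\to0$. Let $\cS$ be the set of limit operators. The \emph{limit set} is $\Lambda=\bigcup_{T\in\cS}T\cK$.
\end{definition}

\begin{lemma}\label{limits}
\begin{enumerate}
\item Suppose $c_j\to0$ and $c_j\|\gamma_j\|$ is bounded. Then a subsequence of $c_j\gamma_j$ converges to a limit operator, uniformly on bounded subsets of $\cK$. The limit is nonzero if $\inf c_j\|\gamma_j\|>0$. Every limit operator arises in this way and preserves $\cK$.
\item The set $\cS$ is closed under composition and under multiplication by $H$ on both sides.
\item If $c_j\gamma_j\to T$, then $c_j\gamma_j^{-1}$ converges to an operator $T^*\in\cS$ with $E(T\phi,\psi)=E(\phi,T^*\psi)$. The operators $T$ and $T^*$ have the same rank.
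\item For $T\in\cS$ the set $T\cK$ is isotropic, so $T$ has rank at most $2n$. Also, $T$ kills every vector with finite $H$-orbit.
\end{enumerate}
\end{lemma}

\begin{proof}
The maps $c_j\gamma_j\colon\cK\to\cK$ are uniformly Lipschitz, so the Arzel\`a--Ascoli theorem gives a convergent subsequence. Convergence extends to $\V$ by linearity. The other claims in (1) follow by evaluating at the vectors $\hat v$, $v\in\Delta$. Part (2) holds because the operator norms are bounded.

By (1) and Lemma~\ref{norms}, every subsequence of $c_j\gamma_j^{-1}$ has a convergent subsequence. Its limit is adjoint to $T$, and the adjoint is unique since $E$ is nondegenerate. Both $T$ and $T^*$ have the rank of the bilinear form $E(T\,\cdot\,,\cdot)$. This proves (3).

Finally, $E(Ty,Tz)=\lim c_j^2E(y,z)=0$ for $y,z\in\cK$. If $\phi$ has finite orbit, then $c_j\gamma_j\phi\to0$.
\end{proof}

The limit set is $H$-invariant. It is orthogonal to every $H$-fixed vector $\phi$, because $E(Ty,\phi)=E(y,T^*\phi)=0$. Suppose that a subgroup of finite index acts nontrivially on an invariant isotropic subset of $\Lambda$. Then the preimage of this subset in $\cL$ satisfies Theorem~\ref{key}. So for the rest of the section we assume that $\lambda_S>1$ and that

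\smallskip
\begin{itemize}
\item[$(*)$] \emph{every subgroup of finite index in $H$ acts trivially on each of its invariant isotropic subsets of $\Lambda$.}
\end{itemize}
\smallskip

\noindent We have to show that $H$ contains a free group of rank two.

\subsection{Operators of minimal rank}

\begin{lemma}\label{triple}
There are $T_1,T_2,T_3\in\cS$ with $T_1T_2T_3\ne0$.
\end{lemma}

\begin{proof}
Write $\lambda=\lambda_S$ and $\rho(r)=N(r)/\lambda^r\ge1$.

\smallskip\noindent\textbf{Case 1: $\rho$ is bounded.}
Choose an element of $S^{3r}$ of norm $N(3r)\geq\lambda^{3r}$, and write it as a product of three elements of $S^r$. Multiply each factor by $\lambda^{-r}$ and let $r\to\infty$ along a subsequence. By Lemma~\ref{limits}(1), we obtain three limit operators with nonzero product.

\smallskip\noindent\textbf{Case 2: $\rho$ is unbounded.}
We show that this contradicts $(*)$. The function $\bar\rho(r)=\max_{q\le r}\rho(q)$ tends to infinity subexponentially. Therefore $\bar\rho(2r_j)/\bar\rho(r_j)^2\to0$ along some sequence $r_j\to\infty$. Indeed, an inequality $\bar\rho(2r)\ge c\bar\rho(r)^2$ with $c>0$ for all large $r$ would force exponential growth. Choose $q_j\le r_j$ with $\rho(q_j)=\bar\rho(r_j)$. Then $q_j\to\infty$, and
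\begin{equation}\label{record}
\frac{N(2q_j)}{N(q_j)^2}\to0,\qquad N(q_j-i)\le\lambda^{-i}N(q_j)\quad(0\le i\le q_j).
\end{equation}

Fix a nonprincipal ultrafilter on the indices $j$. Let $C$ be the set of limits along it of the sequences $\gamma_j\hat v/N(q_j)$. Here $v\in\Delta$, and $\gamma_j\in S^{q_j+i}$ for some $i\geq0$ independent of $j$. The set $C$ is $H$-invariant, and it lies in $\Lambda$ by Lemma~\ref{limits}(1). It is isotropic, since two such sequences satisfy
$$E(\gamma_ju,\gamma_j'v)\lesssim N(2i)N(2q_j)=o\bigl(N(q_j)^2\bigr).$$

Choose $\gamma_j\in S^{q_j}$ of norm $N(q_j)$. For a suitable $v\in\Delta$, the corresponding point $y\in C$ is nonzero. Given $i$, write $\gamma_j=h_j\gamma_j'$ with $h_j\in S^i$ and $\gamma_j'\in S^{q_j-i}$. Along the ultrafilter, $h_j$ equals a fixed element $h$. By~\eqref{record}, $\|h^{-1}y\|\lesssim\lambda^{-i}$, with a constant independent of $i$. For large $i$ we get $h^{-1}y\ne y$, contrary to $(*)$.
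\end{proof}

By Lemma~\ref{triple}, some $T\in\cS$ satisfies $\cS T\cS\ne\{0\}$. Let $\cT$ be the set of such operators of the smallest possible rank, and denote this rank by $m$. The set $\cT$ is closed under taking adjoints and under multiplication by $H$ on both sides.

\begin{lemma}\label{minimal}
Let $T,T'\in\cT$.
\begin{enumerate}
\item There is $h\in H$ with $T^*hT\in\cT$. In particular, the limit operator $T^*h$ is injective on $\im T$.
\item Either $T'T=0$, or $T'$ is injective on $\im T$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose $X,Z\in\cS$ and $z\in\cK$ with $XTZz\ne0$, and put $y=TZz\in\Lambda$. Since $Xy\neq0$, the point $y$ is not fixed by $H$. By $(*)$, its orbit is not isotropic. So for some $h\in H$,
$$0\ne E(hy,y)=E\bigl(Z^*(T^*hT)Zz,z\bigr).$$
Thus $\cS(T^*hT)\cS\ne\{0\}$. The rank of $T^*hT$ is at most $m$, so it equals $m$.

(2) Suppose $T'T\ne0$. By (1), there are $X,Z\in\cS$ such that $X$ is injective on $\im T'$ and $Z^*$ is injective on $\im T^*$. Then $XT'T\ne0$. Its adjoint is nonzero and has image in $\im T^*$, so $Z^*(XT'T)^*\ne0$. In other words, $X(T'T)Z\ne0$. Hence $T'T$ has rank at least $m$.
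\end{proof}

By Lemma~\ref{minimal}(1), we can fix an operator $P=T^*hT\in\cT$. The images of $P$ and $P^*$ are $m$-dimensional subspaces of $\im T^*$, so they coincide. Put
$$V=\im P=\im P^*,\qquad I=P\cK\subset\Lambda.$$
The set $I$ is isotropic and spans $V$.

Define a graph $\mathcal G$ with vertex set $H$ by joining $h$ and $h'$ if $E$ does not vanish on $hV\times h'V$. This graph has no loops. Theorem~\ref{key} follows from the next two lemmas.

\subsection{Free subgroups}

\begin{lemma}\label{pingpong}
If $\mathcal G$ has a clique of size four, then $H$ contains a free group of rank two.
\end{lemma}

\begin{proof}
Let $h_1,\dots,h_4$ be a clique, and put $V_i=h_iV$. Pair the indices by $\bar1=2$, $\bar2=1$, $\bar3=4$, $\bar4=3$. Define
$$T_1=h_1Ph_2^{-1},\qquad T_2=T_1^*,\qquad T_3=h_3Ph_4^{-1},\qquad T_4=T_3^*.$$
Then $T_i\in\cT$, $\im T_i=V_i$ and $\im T_i^*=V_{\bar i}$. So $T_i$ kills $V_j$ exactly when $V_j$ is orthogonal to $V_{\bar i}$, that is, when $j=\bar i$. For $j\ne\bar i$, Lemma~\ref{minimal}(2), applied to $h_jP$ and $T_i$, shows that $T_i$ is injective on $V_j$. It follows that $V_i\cap V_j=0$ for $i\ne j$.

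Identify the space of rays in $\cK$ with the compact set of its unit vectors. The rays in $V_j\cap\cK$ form four disjoint nonempty compact sets. Choose disjoint compact neighborhoods $U_j$ of these sets, so small that $T_i$ has no zeros on $U_j$ for $j\ne\bar i$. Then $T_i$ maps $U_j$ into the interior of $U_i$ for $j\ne\bar i$.

By Lemma~\ref{limits}(1) and (3), there are $a_1,a_3\in H$ such that suitable multiples of $a_1$, $a_2=a_1^{-1}$, $a_3$, $a_4=a_3^{-1}$ approximate $T_1,\dots,T_4$ as closely as we wish, uniformly on the unit vectors of $\cK$. Hence we may assume that $a_iU_j\subset U_i$ for $j\ne\bar i$.

Let $a_{i_1}\cdots a_{i_l}$ be a nonempty reduced word. Choose $j$ different from $i_1$ and $\bar i_l$. The word maps $U_j$ into $U_{i_1}$, so it is not the identity.
\end{proof}

\begin{lemma}\label{clique}
The graph $\mathcal G$ has a clique of size four.
\end{lemma}

\begin{proof}
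First we show that an induced matching in $\mathcal G$ has at most $2n$ edges. Let $h_ih_i'$, $1\le i\le k$, be such a matching, so that there are no other edges between these $2k$ vertices. Choose $y_i\in h_iI$ and $z_i\in h_i'I$ with $E(y_i,z_i)\ne0$. Since $E(y_i,z_j)=0$ for $i\ne j$, the vectors $y_i$ are linearly independent. They form an isotropic set, so $k\le2n$ by~\eqref{dim}.

Next, every induced subgraph with bounded clique size is a finite union of independent sets. This is an argument of Wagon~\cite{Wa}, by induction on the clique size. Take a maximal induced matching in the subgraph. The vertices adjacent to none of its vertices form an independent set. The others lie in at most $4n$ neighborhoods of vertices, and each neighborhood has smaller clique size.

Suppose now that $\mathcal G$ has no clique of size four. Then $H$ is a finite union of independent sets. For an independent set, the union of the corresponding translates $hI$ is isotropic. By~\eqref{dim}, the set $HV$ is therefore covered by finitely many finite-dimensional subspaces $W_1,\dots,W_k$, on each of which $E$ vanishes.

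Let $Z$ be the smallest finite union of subspaces that contains $HV$. It exists by the descending chain condition in $W_1+\dots+W_k$, and it is $H$-invariant by uniqueness. So $H$ permutes the finitely many maximal subspaces of $Z$. One of them, say $W$, contains $V$. It lies in some $W_i$, so $E$ vanishes on it.

The stabilizer of $W$ has finite index in $H$ and preserves the isotropic set $W\cap\Lambda\supset I$. By $(*)$, it fixes $I$ pointwise. Then all limit operators kill $V$, by Lemma~\ref{limits}(4). This contradicts Lemma~\ref{minimal}(1) for the operator $P$.
\end{proof}

\section{The Tits alternative}
\label{alt}

\begin{theorem}\label{tits}
A subgroup $H\subset\Gamma$ that contains no free group of rank two is virtually solvable, and its Hirsch length is bounded in terms of $n$.
\end{theorem}

\begin{proof}
Let $\delta(H)\in\{0,\dots,2n\}$ be the largest dimension of the span of an isotropic subset of $\cL$ fixed pointwise by $H$. We prove by descending induction on $\delta(H)$ that $H$ is elementary amenable, with Hirsch length
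\begin{equation}\label{hirsch}
h(H)\le n^2(4n+1)+4n^2\bigl(2n-\delta(H)\bigr).
\end{equation}
Passing to a subgroup cannot decrease $\delta$. So by (G3) we may assume that $H$ is generated by a finite set $S$, as in Section~\ref{slow}. If $\lambda_S=1$, the claim follows from Theorem~\ref{gap}.

Suppose $\lambda_S>1$, and take $H_1$ and $C$ from Theorem~\ref{key}. Let $K\subset H_1$ be the pointwise stabilizer of $C$. By Lemma~\ref{linear}(3), $H_1/K$ embeds in $\GL_m(\Z)$ with $m\le2n$. It has no free subgroup of rank two, because such a subgroup would lift to $H_1$. By (G1), $H_1/K$ is virtually polycyclic of Hirsch length at most $4n^2$.

Let $C_0$ be an isotropic set, fixed pointwise by $H$, whose span has dimension $\delta(H)$. By Theorem~\ref{key}(2), the union $C_0\cup C$ is isotropic. So each element of $H_1$ acts on it by a single matrix, and this matrix is the identity on the span of $C_0$. Since $H_1$ acts nontrivially on $C$, the set $C$ is not contained in that span. The group $K$ fixes $C_0\cup C$ pointwise, and hence $\delta(K)>\delta(H)$. In particular, this case does not occur when $\delta(H)=2n$. The induction hypothesis for $K$, together with (G3), gives the claim for $H$.

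Now let $H$ be as in the statement. By~\eqref{hirsch} and (G3), it has a locally finite normal subgroup $L$ with virtually solvable quotient. By (G4), $L$ is finite. The centralizer of $L$ has finite index in $H$ and is a central extension of a virtually solvable group. Thus $H$ is virtually solvable.
\end{proof}

\begin{cor}\label{conseq}
Let $\Gamma$ be a cluster modular group.
\begin{enumerate}
\item Every torsion subgroup of $\Gamma$ is finite.
\item A subgroup of $\Gamma$ is amenable if and only if it is virtually solvable.
\item A finitely generated subgroup of $\Gamma$ is virtually nilpotent or has exponential word growth.
\item The group $\Gamma$ contains neither $\Z\wr\Z$ nor Thompson's group $F$.
\end{enumerate}
\end{cor}

\begin{proof}
A virtually solvable torsion group is locally finite, so (1) follows from (G4). Part (2) is immediate, and (3) follows from the Milnor--Wolf theorem on the growth of solvable groups. The group $\Z\wr\Z$ is solvable of infinite Hirsch length, and it is a subgroup of $F$. This gives (4).
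\end{proof}

\section{Growth of a mutation loop}
\label{growth}

\begin{theorem}\label{stretch}
For every $\gamma\in\Gamma$, the number $\lambda(\gamma)$ is an algebraic unit of degree at most $n$, and $\lambda(\gamma)=\lambda(\gamma^{-1})$. If $\lambda(\gamma)=1$, then $\deg\gamma^ru=O(r^{4n+1})$ for every cluster variable $u$.
\end{theorem}

\begin{proof}
The expansion $x^gF(\hat Y)$ shows that $\deg u\asymp|u|$. By Lemma~\ref{norms},
$$\lambda:=\lambda(\gamma)=\lim_{r\to\infty}\|\gamma^r\|^{1/r}=\lambda(\gamma^{-1}).$$
If $\lambda=1$, apply Theorem~\ref{gap} to $S=\{1,\gamma,\gamma^{-1}\}$.

Suppose $\lambda>1$, and put $\rho(r)=\|\gamma^r\|/\lambda^r\ge1$. Choose $r_j\to\infty$ such that $\rho(q)\lesssim\rho(r_j)$ for all $0\le q\le r_j$. Any sequence will do if $\rho$ is bounded, and otherwise we take the successive record values. After passing to a subsequence, there is $v\in\Delta$ for which $\gamma^{r_j}v/\|\gamma^{r_j}\|$ converges to a nonzero lamination $y$. By the choice of $r_j$,
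\begin{equation}\label{decay}
|\gamma^{-i}y|\lesssim\lambda^{-i}\qquad(i\ge0).
\end{equation}

The orbit $C=\{\gamma^iy:i\in\Z\}$ is isotropic, because
$$E(\gamma^iy,y)=\lim_{j\to\infty}\frac{E(\gamma^iv,v)}{\|\gamma^{r_j}\|^2}=0.$$
So $\gamma$ acts on $C$ by a matrix $A$ as in Lemma~\ref{linear}(1). Let $V$ be the span of $C$. By~\eqref{decay}, every eigenvalue of $A$ on $V$ has modulus at least $\lambda$. Since $|A^iz|\le\|\gamma^i\||z|$ for $z\in C$, every such eigenvalue has modulus at most $\lambda$.

The closed convex cone generated by $C$ is $A$-invariant and spans $V$. The function $\sum_{u\in\Delta}E(\cdot,u)$ on $C$ extends linearly to $V$, and it is comparable to the norm on $C$. So the cone contains no line. By the Perron--Frobenius theorem for cones, the spectral radius $\lambda$ is an eigenvalue of $A$. It is therefore an eigenvalue of one of the two diagonal blocks of $A$, and these belong to $\GL_n(\Z)$.
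\end{proof}

\begin{thebibliography}{GHKK}

\bibitem[AMS]{AMS} H.~Abels, G.~Margulis, G.~Soifer, \emph{Semigroups containing proximal linear maps}, Israel J. Math. 91 (1995), 1--30.

\bibitem[ASS]{ASS} I.~Assem, R.~Schiffler, V.~Shramchenko, \emph{Cluster automorphisms}, Proc. London Math. Soc. 104 (2012), 1271--1302.

\bibitem[BDJK]{BDJK} J.~Bell, J.~Diller, M.~Jonsson, H.~Krieger, \emph{Birational maps with transcendental dynamical degree}, Proc. London Math. Soc. 128 (2024).

\bibitem[Bi]{Bi} C.~Birkar, \emph{Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. 193 (2021), 347--405.

\bibitem[BLM]{BLM} J.~Birman, A.~Lubotzky, J.~McCarthy, \emph{Abelian and solvable subgroups of the mapping class groups}, Duke Math. J. 50 (1983), 1107--1120.

\bibitem[BN]{BN} A.~Burcroff, S.~Neville, \emph{Eventual sign coherence}, arXiv:2605.12865.

\bibitem[Can]{Can} S.~Cantat, \emph{Sur les groupes de transformations birationnelles des surfaces}, Ann. of Math. 174 (2011), 299--340.

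\bibitem[Cao]{Cao} P.~Cao, \emph{$F$-invariant in cluster algebras}, arXiv:2306.11438.

\bibitem[CL]{CL} P.~Cao, F.~Li, \emph{The enough $g$-pairs property and denominator vectors of cluster algebras}, Math. Ann. 377 (2020), 1547--1572.

\bibitem[DWZ]{DWZ} H.~Derksen, J.~Weyman, A.~Zelevinsky, \emph{Quivers with potentials and their representations II: Applications to cluster algebras}, J. Amer. Math. Soc. 23 (2010), 749--790.

\bibitem[FSTT]{FSTT} A.~Felikson, M.~Shapiro, H.~Thomas, P.~Tumarkin, \emph{Growth rate of cluster algebras}, Proc. London Math. Soc. 109 (2014), 653--675.

\bibitem[FST]{FST} A.~Felikson, M.~Shapiro, P.~Tumarkin, \emph{Skew-symmetric cluster algebras of finite mutation type}, J. Eur. Math. Soc. 14 (2012), 1135--1180; arXiv:0811.1703.

\bibitem[FG]{FG} V.~Fock, A.~Goncharov, \emph{Cluster ensembles, quantization and the dilogarithm}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009), 865--930.

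\bibitem[FZ1]{FZ1} S.~Fomin, A.~Zelevinsky, \emph{Cluster algebras I: Foundations}, J. Amer. Math. Soc. 15 (2002), 497--529.

\bibitem[FZ4]{FZ4} S.~Fomin, A.~Zelevinsky, \emph{Cluster algebras IV: Coefficients}, Compos. Math. 143 (2007), 112--164.

\bibitem[Fr]{Fr} C.~Fraser, \emph{Braid group symmetries of Grassmannian cluster algebras}, Selecta Math. 26 (2020).

\bibitem[FuG]{FuG} C.~Fu, Y.~Gyoda, \emph{Compatibility degree of cluster complexes}, Ann. Inst. Fourier 74 (2024).

\bibitem[FjG]{FjG} S.~Fujiwara, Y.~Gyoda, \emph{Duality between final-seed and initial-seed mutations in cluster algebras}, SIGMA 15 (2019), 040.

\bibitem[GN]{GN} M.~Gekhtman, T.~Nakanishi, \emph{Asymptotic sign coherence conjecture}, Exp. Math. 31 (2022).

\bibitem[GS]{GS} A.~Goncharov, L.~Shen, \emph{Quantum geometry of moduli spaces of local systems and representation theory}, arXiv:1904.10491.

\bibitem[Gr]{Gr} M.~Gromov, \emph{Groups of polynomial growth and expanding maps}, Publ. Math. IH\'ES 53 (1981), 53--78.

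\bibitem[GHKK]{GHKK} M.~Gross, P.~Hacking, S.~Keel, M.~Kontsevich, \emph{Canonical bases for cluster algebras}, J. Amer. Math. Soc. 31 (2018), 497--608.

\bibitem[Hi]{Hi} J.~Hillman, \emph{Elementary amenable groups and $4$-manifolds with Euler characteristic $0$}, J. Austral. Math. Soc. Ser. A 50 (1991), 160--170.

\bibitem[HL]{HL} J.~Hillman, P.~Linnell, \emph{Elementary amenable groups of finite Hirsch length are locally-finite by virtually-solvable}, J. Austral. Math. Soc. Ser. A 52 (1992), 237--241.

\bibitem[IIO]{IIO} R.~Inoue, T.~Ishibashi, H.~Oya, \emph{Cluster realizations of Weyl groups and higher Teichm\"uller theory}, arXiv:1902.02716.

\bibitem[I1]{I1} T.~Ishibashi, \emph{On a Nielsen--Thurston classification theory for cluster modular groups}, Ann. Inst. Fourier 69 (2019), 515--560.

\bibitem[I2]{I2} T.~Ishibashi, \emph{Fixed point theorem for cluster modular groups}, arXiv:2603.14338.

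\bibitem[IK]{IK} T.~Ishibashi, S.~Kano, \emph{Algebraic entropy of sign-stable mutation loops}, Geom. Dedicata 214 (2021), 79--118.

\bibitem[Iv]{Iv} N.~Ivanov, \emph{Subgroups of Teichm\"uller modular groups}, Transl. Math. Monogr. 115, Amer. Math. Soc., 1992.

\bibitem[Mc]{Mc} J.~McCarthy, \emph{A ``Tits-alternative'' for subgroups of surface mapping class groups}, Trans. Amer. Math. Soc. 291 (1985), 583--612.

\bibitem[NZ]{NZ} T.~Nakanishi, A.~Zelevinsky, \emph{On tropical dualities in cluster algebras}, Contemp. Math. 565 (2012), 217--226.

\bibitem[PS]{PS} Yu.~Prokhorov, C.~Shramov, \emph{Jordan property for groups of birational selfmaps}, Compos. Math. 150 (2014), 2054--2072.

\bibitem[Re]{Re} N.~Reading, \emph{Universal geometric cluster algebras}, Math. Z. 277 (2014), 499--547.

\bibitem[Se]{Se} D.~Segal, \emph{Polycyclic groups}, Cambridge Univ. Press, 1983.

\bibitem[Th]{Th} W.~Thurston, \emph{On the geometry and dynamics of diffeomorphisms of surfaces}, Bull. Amer. Math. Soc. 19 (1988), 417--431.

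\bibitem[Ti]{Ti} J.~Tits, \emph{Free subgroups in linear groups}, J. Algebra 20 (1972), 250--270.

\bibitem[U]{U} C.~Urech, \emph{Subgroups of elliptic elements of the Cremona group}, J. Reine Angew. Math. 770 (2021), 27--57.

\bibitem[Wa]{Wa} S.~Wagon, \emph{A bound on the chromatic number of graphs without certain induced subgraphs}, J. Combin. Theory Ser. B 29 (1980), 345--346.

\bibitem[Wi]{Wi} F.~Wirth, \emph{The generalized spectral radius and extremal norms}, Linear Algebra Appl. 342 (2002), 17--40.

\end{thebibliography}

\end{document}
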